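\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\dd}{\mathrm d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Inj}{\operatorname{Inj}}
\newcommand{\bi}{\boldsymbol i}
\newcommand{\bj}{\boldsymbol j}
\newcommand{\bp}{\boldsymbol p}

\title{Recovering a Path and its Length from a Group-like Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a group-like tensor series \(g\) over a real or complex Banach space, with any reasonable tensor norms, is the signature of a path of bounded variation if and only if the sequence \((n!\|g_n\|)^{1/n}\) is bounded. The sequence then converges to the length of the unique shortest path with signature \(g\). This determines the range of the signature on paths of bounded variation, answering a question of B.~Hambly and T.~Lyons. It contains the length conjecture, recently proved by F.~Medwed, where the path is given in advance. We obtain the path from a character of a commutative Banach algebra of operators that delete factors from tensors of high degree. Over a real Hilbert space we also give an explicit formula for the path, which converges uniformly without any regularity assumption.
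\end{abstract}

\tableofcontents

\section*{Preamble}

This article was written by an AI model, starting from the proof of the length conjecture in \cite{Med26}. The theorem of that paper is not assumed here, and it is recovered as Corollary~\ref{cor:length}. The new results are Theorems~\ref{thm:range} and~\ref{thm:inversion}.

\section{Motivation and historical context}

The iterated integrals of a continuous path \(\gamma\) of bounded variation form a tensor series \(S(\gamma)=(S_n(\gamma))_{n\geq0}\), its \emph{signature}, whose study goes back to K.T.~Chen \cite{Che54}. Two restrictions on this series are classical. It is \emph{group-like}, which means that it satisfies the shuffle relations of R.~Ree \cite{Ree58}. It also decays factorially: \(\|S_n(\gamma)\|\leq L(\gamma)^n/n!\), where \(L(\gamma)\) is the length.

B.~Hambly and T.~Lyons \cite{HL10} showed that each signature comes from a unique \emph{tree-reduced} path, and H.~Boedihardjo, X.~Geng, T.~Lyons and D.~Yang \cite{BGLY16} carried this over to rough paths in real Banach spaces. For continuously differentiable paths of unit speed, \cite{HL10} also found that the rate of decay equals the length. J.~Chang, T.~Lyons and H.~Ni \cite{CLN18} conjectured the same for all tree-reduced paths of bounded variation. After the partial results \cite{BG19,BG23}, this \emph{length conjecture} was proved by F.~Medwed \cite{Med26} for all real Banach spaces and all reasonable tensor norms. Related questions on the tails of pure rough paths and of logarithmic signatures are treated in \cite{LG26} and \cite{Bog26}.

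All of these results begin with a path. Hambly and Lyons also asked which tensor series are signatures, and how to reconstruct the reduced path \cite[Section~1.5]{HL10}. In addition they left open whether signatures with a given rate of decay correspond to paths of finite length \cite[Section~3]{HL10}. Every finite truncation of a group-like series over \(\R^d\) comes from a path, by Chow's theorem, and E.~Le~Donne and R.~Z\"ust \cite{LZ19} identified the signatures as the series whose truncations have bounded Carnot--Carath\'eodory norms. Those norms are themselves infima over paths, however. To our knowledge, no criterion in terms of the size of the coefficients was known.

We show that the two classical restrictions are the only ones. For \emph{every} group-like series \(g\),
\begin{equation}\label{eq:main}
 \limsup_{n\to\infty}\bigl(n!\|g_n\|\bigr)^{1/n}=\min\{L(\gamma)\mid S(\gamma)=g\},\qquad\min\varnothing:=\infty .
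\end{equation}
This is the analogue for signatures of the Paley--Wiener theorem: a growth condition characterises the range of the transform, and the rate of growth measures the size of the preimage. The length conjecture is the case of \eqref{eq:main} in which the space is real and the right-hand side is already known to be finite. Its proof in \cite{Med26} starts from a polygon inscribed in the path and uses the Stone--Weierstrass theorem along the path, so it is not available when the path has yet to be found.

Our second result concerns reconstruction. T.~Lyons and W.~Xu inverted the signature for piecewise linear and for \(C^1\) paths \cite{LX17,LX18}, and X.~Geng \cite{Gen17} gave a multi-step geometric procedure for finite-dimensional rough paths. The \emph{insertion method} of J.~Chang and T.~Lyons \cite{CL19} is a closed formula. A.~Fermanian, J.~Chang, T.~Lyons and G.~Biau \cite{FCLB23} proved its convergence for piecewise linear paths, along a subsequence of levels and for the projective norm. Theorem~\ref{thm:inversion} shows that a weighted average over the levels of its Euclidean version converges uniformly for every tree-reduced path of bounded variation in a real Hilbert space.

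The proof of \eqref{eq:main} rests on the following observation. In a tensor of large degree \(n\), deleting one factor moves the relative position \(i/n\) of every other factor by \(O(1/n)\). Operators that delete factors, with weights depending on their relative positions, therefore commute as \(n\to\infty\). The shuffle relations say that \(g\) is a joint eigenvector for some of these operators. Gelfand theory extends the eigenvalues to a character on all of them, and this character behaves like the derivative of a path. At first it may be complex, and it may take values in a bidual. A uniqueness argument then shows that it comes from a path in the given space.

Several ingredients have been used before. Supermultiplicativity comes from \cite{CLN18}, and the use of roots of unity to exclude vanishing levels from \cite{BG19}. Reading the position of a tensor factor as a time, through order statistics, underlies \cite{HL10,CL19,CTM21}. Random deletion of letters has been studied for probability measures on words, for example in \cite{CE17}; our argument needs no positivity. Passing to bounded sequences modulo null sequences is a device of S.K.~Berberian \cite{Ber62}. Finally, Section~\ref{sec:moments} follows \cite{Med26} in expressing high powers of a coordinate through the full signature, and Bernstein polynomials serve for localisation in the appendix of that paper.

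\section{Preliminaries}

Let \(\K\) be \(\R\) or \(\mathbb C\), and let \(V\) be a Banach space over \(\K\). Tensor products and dual spaces are taken over \(\K\). We write
\[
 \Delta_n(T):=\{(t_1,\dots,t_n)\mid 0\leq t_1<\dots<t_n\leq T\},\qquad\Delta_n:=\Delta_n(1).
\]

\subsection{Tensor series and reasonable tensor norms}

A permutation \(\sigma\in\mathrm{Sym}(n)\) acts on tuples by \(t\cdot\sigma:=(t_{\sigma(1)},\dots,t_{\sigma(n)})\) and on tensors by \((v_1\otimes\dots\otimes v_n)\cdot\sigma:=v_{\sigma(1)}\otimes\dots\otimes v_{\sigma(n)}\). If \(F\) is a function of tuples or of tensors, we put \(F^\sigma(x):=F(x\cdot\sigma)\).

Let \(V^{\otimes n}\) be the completion of the \(n\)th algebraic tensor power in a given norm, with \(V^{\otimes0}=\K\) and \(V^{\otimes1}=V\). Put \(E_n:=(V^{\otimes n})^*\) and \(T((V)):=\prod_{n\geq0}V^{\otimes n}\). All norms are denoted by \(\|\cdot\|\), and \(\langle\Phi,x\rangle\) means \(\Phi(x)\).

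\begin{definition}[Reasonable tensor norms, comp.~\cite{CLN18,Med26}]
The norms are \emph{reasonable} if, for all \(k,n\in\N\),
\begin{enumerate}[label=\arabic*)]
 \item \(\|a\otimes b\|\leq\|a\|\|b\|\) for \(a\in V^{\otimes k}\) and \(b\in V^{\otimes n}\),
 \item permutations act isometrically on \(V^{\otimes n}\),
 \item \(\|\Phi\otimes\Psi\|\leq\|\Phi\|\|\Psi\|\) for \(\Phi\in E_k\) and \(\Psi\in E_n\).
\end{enumerate}
\end{definition}

We assume this throughout. By 3) and the Hahn--Banach theorem, equality holds in 1), and the contraction \(\Phi\otimes\id\colon V^{\otimes(k+n)}\to V^{\otimes n}\) has norm at most \(\|\Phi\|\). By 1), if \(\Xi\in E_{k+n}\) and \(b\in V^{\otimes n}\), then \(\Xi(\cdot\otimes b)\) belongs to \(E_k\) and has norm at most \(\|\Xi\|\|b\|\).

\subsection{Group-like series}

Let \(\Inj(k,m)\) be the set of tuples \(\bi=(i_1,\dots,i_k)\) of distinct elements of \(\{1,\dots,m\}\). For \(x\in V^{\otimes m}\), let \(x^{\bi}\) be obtained by moving the factors in positions \(i_1,\dots,i_k\) to the front, in this order, and keeping the order of the remaining factors. For example, \((v_1\otimes v_2\otimes v_3\otimes v_4)^{(4,2)}=v_4\otimes v_2\otimes v_1\otimes v_3\).

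\begin{definition}
A series \(g\in T((V))\) is \emph{group-like} if \(g_0=1\) and
\begin{equation}\label{eq:grouplike}
 \sum_{1\leq i_1<\dots<i_k\leq k+n}g_{k+n}^{\bi}=g_k\otimes g_n\qquad\text{for all }k,n\geq0 .
\end{equation}
We set
\[
 a_n:=n!\|g_n\|,\qquad\Lambda_n(g):=a_n^{1/n},\qquad\ell(g):=\limsup_{n\to\infty}\Lambda_n(g)\in[0,\infty].
\]
\end{definition}

For \(V=\K^d\), a series is group-like exactly when its coefficients \(g_w\), indexed by words \(w\), define a character of the shuffle algebra.

\subsection{Paths and their signatures}

We write \(BV\) for the continuous paths \(\gamma\colon[0,T]\to V\) of finite length \(L(\gamma)\), where \(T\geq0\) is arbitrary. The signature of \(\gamma\) has the levels
\[
 S_n(\gamma):=\int_{\Delta_n(T)}\dd\gamma(t_1)\otimes\dots\otimes\dd\gamma(t_n).
\]
It does not change under translation or under passage to the arc length parametrisation. Splitting \(\Delta_k(T)\times\Delta_n(T)\) according to the order of the variables shows that \(S(\gamma)\) is group-like. The factorial bound reads
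\begin{equation}\label{eq:upper}
 \Lambda_n(S(\gamma))\leq L(\gamma)\qquad\text{for all }n\in\N .
\end{equation}
For a \emph{box} \(R=[s_1,t_1]\times\dots\times[s_n,t_n]\) we put
\[
 \gamma(R):=(\gamma(t_1)-\gamma(s_1))\otimes\dots\otimes(\gamma(t_n)-\gamma(s_n)).
\]
If \(I_1,\dots,I_q\) is the subdivision of \([0,T]\) into \(q\) equal intervals, then
\begin{equation}\label{eq:riemann}
 S_n(\gamma)=\lim_{q\to\infty}\sum_{i_1<\dots<i_n}\gamma(I_{i_1}\times\dots\times I_{i_n}).
\end{equation}

A path is \emph{tree-reduced} if \(t\mapsto S(\gamma|_{[0,t]})\) is injective in the arc length parametrisation. We need the next theorem only to translate between shortest paths and tree-reduced paths.

\begin{theorem}[{\cite[Corollary~1.6]{HL10}, \cite[Lemma~4.6, Remark~4.1]{BGLY16}}]\label{thm:reduced}
Let \(\K=\R\) and \(\gamma\in BV\). Up to translation and reparametrisation, exactly one tree-reduced path in \(BV\) has signature \(S(\gamma)\). Its length is at most \(L(\gamma)\).
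\end{theorem}

\section{The range theorem and its proof}

The result that we strengthen is the following.

\begin{theorem}[\cite{Med26}]\label{thm:medwed}
If \(\K=\R\) and \(\gamma\in BV\) is tree-reduced, then \(\Lambda_n(S(\gamma))\to L(\gamma)\) as \(n\to\infty\).
\end{theorem}

We first record that the supermultiplicativity found in \cite{CLN18} does not require a path.

\begin{lemma}[comp.~\cite{CLN18}]\label{lem:super}
If \(g\) is group-like, then \(a_ka_n\leq a_{k+n}\) for all \(k,n\geq0\), and \(\ell(g)=\sup_{n\geq1}\Lambda_n(g)\).
\end{lemma}
\begin{proof}
Taking norms in \eqref{eq:grouplike} gives \(\|g_k\|\|g_n\|\leq\binom{k+n}{k}\|g_{k+n}\|\), which is the first assertion. It implies \(\Lambda_k(g)\leq\Lambda_{qk}(g)\) for all \(q\in\N\), and hence the second.
\end{proof}

\subsection{Technical prerequisites to the proof}

The next definition lists the properties that the functions \(\langle\Phi,\dot\gamma(t_1)\otimes\dots\otimes\dot\gamma(t_k)\rangle\) have when \(\gamma\) is a path of speed at most one with signature \(g\). Complex values are allowed even if \(\K=\R\).

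\begin{definition}[Virtual path]
A \emph{virtual path} is a family \(u\) of \(\K\)-linear maps
\[
 E_k\to L^\infty([0,1]^k;\mathbb C),\qquad\Phi\mapsto u_\Phi,\qquad k\geq0,
\]
with \(\|u_\Phi\|_\infty\leq\|\Phi\|\) and with \(u_c=c\) for \(c\in E_0=\K\), such that almost everywhere
\begin{enumerate}[label=(V\arabic*)]
 \item\label{V1} \(u_{\Phi\otimes\Psi}(s,t)=u_\Phi(s)\,u_\Psi(t)\) for all \(\Phi\in E_k\) and \(\Psi\in E_n\),
 \item\label{V2} \(u_{\Phi^\sigma}(t)=u_\Phi(t\cdot\sigma)\) for all \(\Phi\in E_k\) and \(\sigma\in\mathrm{Sym}(k)\).
\end{enumerate}
It \emph{represents} \(g\in T((V))\) if, for all \(k,n\geq0\) and \(\Xi\in E_{k+n}\),
\begin{enumerate}[label=(V\arabic*),start=3]
 \item\label{V3} \(\displaystyle\int_{\Delta_n}u_\Xi(s,t)\,\dd t=u_{\Xi(\cdot\otimes g_n)}(s)\) for almost every \(s\in[0,1]^k\).
\end{enumerate}
\end{definition}

The case \(k=0\) of \ref{V3} is
\begin{equation}\label{eq:represents}
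 \int_{\Delta_n}u_\Theta(t)\,\dd t=\langle\Theta,g_n\rangle,\qquad\Theta\in E_n .
\end{equation}
In particular, a virtual path represents at most one series.

\begin{example}\label{ex:induced}
Let \(\gamma\colon[0,1]\to V\) be \(1\)-Lipschitz and let \(\Phi\in E_k\). The function \(R\mapsto\langle\Phi,\gamma(R)\rangle\) is additive on boxes and is bounded by \(\|\Phi\|\) times the volume of \(R\). It therefore extends to a bounded functional on \(L^1([0,1]^k)\). So there is a unique \(u^\gamma_\Phi\in L^\infty([0,1]^k)\), of norm at most \(\|\Phi\|\), with
\[
 \int_Ru^\gamma_\Phi=\langle\Phi,\gamma(R)\rangle\qquad\text{for all boxes }R .
\]
Properties \ref{V1} and \ref{V2} follow by integrating over boxes. By \eqref{eq:riemann}, we have \(\int_{R\times\Delta_n}u^\gamma_\Xi=\langle\Xi,\gamma(R)\otimes S_n(\gamma)\rangle\). Thus \(u^\gamma\) is a virtual path representing \(S(\gamma)\).
\end{example}

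The range theorem reduces to the following statement, which is proved in Section~\ref{sec:technical}.

\begin{proposition}\label{prop:technical}
Let \(g\) be group-like with \(\ell(g)=1\).
\begin{enumerate}[label=(\roman*)]
 \item There is a virtual path representing \(g\).
 \item There is a \(1\)-Lipschitz path \(\gamma\colon[0,1]\to V\) with \(\gamma(0)=0\) such that every virtual path representing \(g\) equals \(u^\gamma\).
\end{enumerate}
\end{proposition}

\subsection{The proof of the range theorem}

\begin{theorem}[Range theorem]\label{thm:range}
Let \(V\) be a real or complex Banach space with reasonable tensor norms. A series \(g\in T((V))\) is the signature of a path of bounded variation if and only if it is group-like and \(\ell(g)<\infty\). In this case the following limit exists, and
\[
 \lim_{n\to\infty}\bigl(n!\|g_n\|\bigr)^{1/n}=\min\{L(\gamma)\mid\gamma\in BV,\ S(\gamma)=g\}.
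\]
The minimum is attained by exactly one path that starts at \(0\) and is parametrised by arc length.
\end{theorem}

\begin{proof}
Signatures are group-like, and \eqref{eq:upper} shows that \(\ell(g)\leq L(\gamma)\) whenever \(S(\gamma)=g\). Conversely, let \(g\) be group-like with \(\ell(g)<\infty\). If \(\ell(g)=0\), then \(g=(1,0,0,\dots)\) by Lemma~\ref{lem:super}, and all assertions hold with the constant path. Otherwise, replacing \(g_n\) by \(\ell(g)^{-n}g_n\) and rescaling paths accordingly, we may assume that \(\ell(g)=1\). Let \(\gamma\) be the path of Proposition~\ref{prop:technical}.

\medskip\noindent\textit{Existence.} By the two parts of the proposition, \(u^\gamma\) represents \(g\). It also represents \(S(\gamma)\), so \(S(\gamma)=g\). We have \(L(\gamma)\leq1\), while every path with signature \(g\) has length at least \(\ell(g)=1\). Hence \(\gamma\) is a shortest path and has length one. Being \(1\)-Lipschitz on \([0,1]\), it is parametrised by arc length.

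\medskip\noindent\textit{Uniqueness.} Let \(\tilde\gamma\colon[0,1]\to V\) be a shortest path that starts at \(0\) and is parametrised by arc length. By Example~\ref{ex:induced}, \(u^{\tilde\gamma}\) represents \(g\), so \(u^{\tilde\gamma}=u^\gamma\). Integrating over \([0,t]\) gives \(\langle f,\tilde\gamma(t)\rangle=\langle f,\gamma(t)\rangle\) for all \(f\in V^*\), so \(\tilde\gamma=\gamma\).

\medskip\noindent\textit{Convergence.} By Lemma~\ref{lem:super}, the non-empty set \(\mathcal S:=\{n\geq1\mid g_n\neq0\}\) is closed under addition. Let \(p\) be its greatest common divisor and put \(\zeta:=e^{2\pi\mathrm i/p}\). Setting \(\tilde u_\Phi:=\zeta^ku^\gamma_\Phi\) for \(\Phi\in E_k\) defines a virtual path. It represents \(g\), because for each \(n\) either \(\zeta^n=1\) or \(g_n=0\). Hence \(\zeta u^\gamma_f=u^\gamma_f\) for all \(f\in V^*\). As \(\gamma\) is not constant, \(p=1\), and so \(\mathcal S\) contains all integers from some \(n_0\) on.

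Fix \(k\in\mathcal S\) and write \(n\geq n_0\) as \(n=qk+r\) with \(n_0\leq r<n_0+k\). Then \(a_n\geq a_k^qa_r\) and \(a_r>0\), which gives \(\liminf_n\Lambda_n(g)\geq\Lambda_k(g)\). Taking the supremum over \(k\) shows that \(\Lambda_n(g)\to\ell(g)\).
\end{proof}

For real spaces, Theorem~\ref{thm:reduced} identifies the shortest path with the tree-reduced one.

\begin{corollary}\label{cor:length}
Let \(\K=\R\). The signature is a bijection from the tree-reduced paths in \(BV\), up to translation and reparametrisation, onto the group-like series with \(\ell(g)<\infty\). For these paths \(\Lambda_n(S(\gamma))\to L(\gamma)\), so that Theorem~\ref{thm:medwed} holds.
\end{corollary}

On the tensor powers of \(\R^d\), the largest absolute value of a coefficient is a reasonable norm. With Lemma~\ref{lem:super}, this choice gives a criterion in coordinates.

\begin{corollary}
Let \(g\) be a real character of the shuffle algebra on \(d\) letters, and let \(C\geq0\). Then \(g\) is the signature of a path \([0,1]\to\R^d\) with \(C\)-Lipschitz coordinates if and only if
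\[
 |g_w|\leq\frac{C^{|w|}}{|w|!}\qquad\text{for every non-empty word }w .
\]
\end{corollary}

The signature of a weakly geometric rough path is group-like \cite[Chapters~7 and~9]{FV10}. Two such rough paths have the same signature exactly when they are tree-like equivalent \cite[Theorem~1.1]{BGLY16}. Hence the decay of the signature detects finite length among rough paths.

\begin{corollary}
A weakly geometric \(p\)-rough path \(\mathbf X\) over \(\R^d\), for any \(p\geq1\), is tree-like equivalent to a path of bounded variation if and only if \(\ell(S(\mathbf X))<\infty\).
\end{corollary}

\begin{remark}
For \(\K=\mathbb C\) the signature forgets more than tree-like pieces. In \(V=\mathbb C\), for instance, it depends only on the increment of the path. The uniqueness of the shortest path in Theorem~\ref{thm:range} holds nevertheless.
\end{remark}

\section{Proof of the technical proposition}\label{sec:technical}

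In this section \(g\) is group-like with \(\ell(g)=1\). By Lemma~\ref{lem:super}, \(a_n\leq1\) for all \(n\), and \(a_n>0\) for infinitely many \(n\). The proof has four steps.
\begin{itemize}
 \item In Section~\ref{sec:operators} we define the deletion operators and establish their algebraic relations.
 \item In Section~\ref{sec:character} we turn a character of the algebra they generate into a virtual path. This proves part (i).
 \item In Section~\ref{sec:moments} we show that \(g\) determines certain moments of a virtual path, and that such moments determine a continuous function.
 \item In Section~\ref{sec:path} we apply this three times to prove part (ii).
\end{itemize}

\subsection{Deletion operators}\label{sec:operators}

The numbers \(a_n\) may tend to zero, so we measure sequences against the weights
\[
 \omega_n:=(n+1)\max_{m\geq n}\frac{a_m}{m+1}.
\]
The maximum exists and is positive. We have \(a_n\leq\omega_n\) for all \(n\), and \(a_m=\omega_m\) whenever \(m\) attains one of these maxima, which happens for infinitely many \(m\). Moreover,
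\begin{equation}\label{eq:weights}
 \omega_{n+k}\leq\frac{n+k+1}{n+1}\,\omega_n .
\end{equation}
Let \(\mathcal X\) be the space of all \(\xi\in T((V))\) with \(\|\xi_n\|=O(\omega_n)\), modulo those with \(\|\xi_n\|=o(\omega_n)\). It is a Banach space over \(\K\) with the quotient norm \(\limsup_n\|\xi_n\|/\omega_n\). The element
\[
 G:=(n!\,g_n)_{n\geq0}\in\mathcal X
\]
has norm one. In particular, it is not zero.

Let \(\mathcal R_k\) be the space of bounded, Riemann integrable, real functions on \([0,1]^k\). For \(F\in\mathcal R_k\) and \(\Phi\in E_k\), define
\begin{equation}\label{eq:D}
 \bigl(D(F,\Phi)\xi\bigr)_n:=\frac{n!}{(n+k)!}\sum_{\bi\in\Inj(k,n+k)}F\Bigl(\frac{\bi}{n+k}\Bigr)\,(\Phi\otimes\id)\bigl(\xi_{n+k}^{\bi}\bigr).
\end{equation}
This expression is linear in \(F\) and in \(\Phi\). For \(k=0\) it is multiplication by the scalar \(F\Phi\). We write \((F\otimes H)(s,t):=F(s)H(t)\).

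\begin{lemma}[Relations between deletion operators]\label{lem:D}
Formula \eqref{eq:D} defines bounded operators on \(\mathcal X\). For \(F\in\mathcal R_k\), \(H\in\mathcal R_m\), \(\Phi\in E_k\), \(\Psi\in E_m\), \(\Xi\in E_{k+m}\) and \(\sigma\in\mathrm{Sym}(k)\),
\begin{enumerate}[label=(\alph*)]
 \item \(\|D(F,\Phi)\|\leq\|F\|_{L^1}\|\Phi\|\),
 \item \(D(F^\sigma,\Phi^\sigma)=D(F,\Phi)\),
 \item \(D(F\otimes H,\Phi\otimes\Psi)=D(F,\Phi)\,D(H,\Psi)\),
 \item \(D(F\otimes\mathbf 1_{\Delta_m},\Xi)\,G=D\bigl(F,\Xi(\cdot\otimes g_m)\bigr)\,G\).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set \(\Inj(k,n+k)\) has \((n+k)!/n!\) elements, and its proportion in the grid \(\{1,\dots,n+k\}^k\) tends to one. The average of \(|F(\bi/(n+k))|\) over it therefore tends to \(\|F\|_{L^1}\), and
\[
 \|(D(F,\Phi)\xi)_n\|\leq\bigl(\|F\|_{L^1}+o(1)\bigr)\|\Phi\|\,\|\xi_{n+k}\|.
\]
By \eqref{eq:weights}, the operator is well defined on \(\mathcal X\) and satisfies (a).

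(b) We have \((\Phi^\sigma\otimes\id)(x^{\bi})=(\Phi\otimes\id)(x^{\bi\cdot\sigma})\), and \(\bi\mapsto\bi\cdot\sigma\) is a bijection of \(\Inj(k,n+k)\).

(c) and (d). By (a) and approximation in \(L^1\), we may assume that \(F\) is continuous. Put \(M:=n+k+m\). Write an element of \(\Inj(k+m,M)\) as \((\bi,\bj)\), with \(\bi\) of length \(k\). Let \(p_r\) be the rank of \(i_r\) in \(\{1,\dots,M\}\setminus\{j_1,\dots,j_m\}\). Then \((\bi,\bj)\mapsto(\bp,\bj)\) is a bijection onto \(\Inj(k,n+k)\times\Inj(m,M)\), and
\[
 x^{(\bi,\bj)}=Q_{\bp}(x^{\bj}),\qquad\text{where }Q_{\bp}(y):=y^{(m+p_1,\dots,m+p_k)}.
\]
Since \(0\leq i_r-p_r\leq m\), the difference \(F(\bi/M)-F(\bp/(n+k))\) tends to zero uniformly as \(n\to\infty\). For \(\xi\in\mathcal X\) it follows that, up to an error of norm \(o(\omega_n)\),
\begin{equation}\label{eq:twostep}
 \bigl(D(F\otimes H,\Xi)\xi\bigr)_n
 =\frac{n!}{M!}\sum_{\bp}F\Bigl(\frac{\bp}{n+k}\Bigr)(\Xi\otimes\id)\,Q_{\bp}\Bigl(\sum_{\bj}H\Bigl(\frac{\bj}{M}\Bigr)\xi_M^{\bj}\Bigr).
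\end{equation}
For \(b\in V^{\otimes m}\) and \(c\in V^{\otimes(n+k)}\), the definition of \(Q_{\bp}\) gives
\begin{equation}\label{eq:Q}
 (\Xi\otimes\id)\,Q_{\bp}(b\otimes c)=\bigl(\Xi(\cdot\otimes b)\otimes\id\bigr)(c^{\bp}).
\end{equation}

If \(\Xi=\Phi\otimes\Psi\), then \eqref{eq:Q} extends by linearity and continuity to the identity \((\Xi\otimes\id)Q_{\bp}(y)=(\Phi\otimes\id)\bigl([(\Psi\otimes\id)y]^{\bp}\bigr)\) for all \(y\in V^{\otimes M}\). The right-hand side of \eqref{eq:twostep} is then \((D(F,\Phi)D(H,\Psi)\xi)_n\), which proves (c).

If \(H=\mathbf 1_{\Delta_m}\) and \(\xi=G\), then the inner sum in \eqref{eq:twostep} equals \(M!\,g_m\otimes g_{n+k}\) by \eqref{eq:grouplike}. By \eqref{eq:Q}, the right-hand side of \eqref{eq:twostep} is \((D(F,\Xi(\cdot\otimes g_m))G)_n\), which proves (d).
\end{proof}

\subsection{Construction of a virtual path}\label{sec:character}

We use the Gelfand--Mazur theorem in the following form \cite[\S14]{BD73}: a normed algebra over \(\K\) that is a field is isomorphic, as a \(\K\)-algebra, to \(\K\) or to \(\mathbb C\).

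\begin{proof}[Proof of Proposition~\ref{prop:technical}(i)]
Let \(\mathcal A\) be the norm-closed linear span of all the operators \(D(F,\Phi)\). By Lemma~\ref{lem:D}(c) it is a unital Banach algebra over \(\K\). It is commutative, by (c) together with (b) for the permutation that exchanges the two blocks of variables.

The set \(\{A\in\mathcal A\mid AG=0\}\) is an ideal, and it is proper because \(G\neq0\). It lies in a maximal ideal, which is closed. Applying the Gelfand--Mazur theorem to the quotient gives a continuous unital homomorphism of \(\K\)-algebras \(\chi\colon\mathcal A\to\mathbb C\) with
\begin{equation}\label{eq:chi}
 \chi(A)=0\qquad\text{whenever }AG=0 .
\end{equation}
As \(|\chi(A)|^q=|\chi(A^q)|\leq\|\chi\|\|A\|^q\) for all \(q\in\N\), we have \(|\chi(A)|\leq\|A\|\).

By Lemma~\ref{lem:D}(a), for every \(\Phi\in E_k\) there is a unique \(u_\Phi\in L^\infty([0,1]^k;\mathbb C)\) with
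\[
 \chi(D(F,\Phi))=\int_{[0,1]^k}F\,u_\Phi\qquad\text{for all }F\in\mathcal R_k ,
\]
and \(\|u_\Phi\|_\infty\leq\|\Phi\|\). The map \(\Phi\mapsto u_\Phi\) is \(\K\)-linear, and \(u_c=c\) for \(c\in E_0\). Applying \(\chi\) to (c) and to (b) gives \ref{V1} and \ref{V2}. By (d) and \eqref{eq:chi},
\[
 \int_{[0,1]^k}F(s)\int_{\Delta_m}u_\Xi(s,t)\,\dd t\,\dd s=\int_{[0,1]^k}F(s)\,u_{\Xi(\cdot\otimes g_m)}(s)\,\dd s
\]
for all \(F\in\mathcal R_k\), which is \ref{V3}.
\end{proof}

\subsection{Moments and localisation}\label{sec:moments}

For \(N\geq0\) and \(1\leq j\leq n\), let
\[
 \Omega=\Omega_{N,n,j}:=\{(r,t)\in[0,1]^N\times\Delta_n\mid r_1,\dots,r_N<t_j\}.
\]
This set is defined by order relations between the coordinates. Up to a null set it is therefore the disjoint union of the simplices \(\Delta_{N+n}\cdot\sigma\), where \(\sigma\) runs through some subset \(\Sigma\subseteq\mathrm{Sym}(N+n)\). Put
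\[
 g[\Omega]:=\sum_{\sigma\in\Sigma}g_{N+n}\cdot\sigma\in V^{\otimes(N+n)}.
\]
Let \(u\) be a virtual path representing \(g\). Applying \ref{V2} and then \ref{V3} on each simplex gives
\begin{equation}\label{eq:Omega}
 \int_\Omega u_\Xi(s,r,t)\,\dd r\,\dd t=u_{\Xi(\cdot\otimes g[\Omega])}(s),\qquad\Xi\in E_{k+N+n},
\end{equation}
for almost every \(s\in[0,1]^k\). For \(f\in V^*\), define
\[
 X^u_f(t):=\int_0^tu_f(r)\,\dd r .
\]
Taking \(k=0\) and \(\Xi=f^{\otimes N}\otimes\Theta\) in \eqref{eq:Omega} and using \ref{V1}, we obtain
\begin{equation}\label{eq:moments}
 \int_{\Delta_n}X^u_f(t_j)^N\,u_\Theta(t)\,\dd t=\bigl\langle f^{\otimes N}\otimes\Theta,\,g[\Omega_{N,n,j}]\bigr\rangle,\qquad\Theta\in E_n .
\end{equation}
The right-hand side does not involve \(u\). The next lemma shows that these moments determine \(X^u_f\), because \(a_n\) does not decay exponentially.

\begin{lemma}[Moments determine the function]\label{lem:separation}
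Let \(u\) and \(\tilde u\) be virtual paths representing \(g\), and let \(X,Y\colon[0,1]\to\mathbb C\) be continuous. Suppose that
\[
 \int_{\Delta_n}X(t_j)^N\,u_\Theta(t)\,\dd t=\int_{\Delta_n}Y(t_j)^N\,\tilde u_\Theta(t)\,\dd t
\]
for all \(N\geq0\), \(1\leq j\leq n\) and \(\Theta\in E_n\). Then \(X=Y\).
\end{lemma}

\begin{proof}
By linearity, the hypothesis holds with any complex polynomial in place of the \(N\)th power. Suppose that \(X(\tau)\neq Y(\tau)\) for some \(\tau\in(0,1)\). Composing both functions with the same affine map of \(\mathbb C\), we may assume that \(X(\tau)=1\) and \(Y(\tau)=0\). Choose \(\delta>0\) such that \(I:=[\tau-\delta,\tau+\delta]\subset(0,1)\) and
\[
 |1-X|\leq\tfrac1{16},\qquad|Y|\leq\tfrac1{16}\qquad\text{on }I .
\]
Consider the polynomials
\[
 P_N(z):=\sum_{i=N}^{2N}\binom{2N}{i}z^i(1-z)^{2N-i},\qquad 1-P_N(z)=\sum_{i=0}^{N-1}\binom{2N}{i}z^i(1-z)^{2N-i}.
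\]
If \(|z|\leq\frac1{16}\), then \(|z|\leq|1-z|\), and so \(|P_N(z)|\leq(4|z||1-z|)^N\leq2^{-N}\). In the same way, \(|1-P_N(z)|\leq2^{-N}\) if \(|1-z|\leq\frac1{16}\). For every \(z\), both sums are bounded in modulus by \((|z|+|1-z|)^{2N}\). Hence there is a constant \(K>1\), independent of \(N\), such that
\begin{equation}\label{eq:polybounds}
 \max\bigl\{|1-P_N(X)|,\,|P_N(Y)|\bigr\}\leq
 \begin{cases}2^{-N}&\text{on }I,\\K^N&\text{on }[0,1].\end{cases}
\end{equation}

Take \(j:=\lceil\tau n\rceil\). Under the probability measure \(n!\,\dd t\) on \(\Delta_n\), the coordinate \(t_j\) is distributed as the \(j\)th smallest of \(n\) independent uniform points of \([0,1]\). If \(t_j<\tau-\delta\), then at least \(\tau n\) of the points lie in \([0,\tau-\delta]\). If \(t_j>\tau+\delta\), then at most \(\tau n\) of them lie in \([0,\tau+\delta]\). By Hoeffding's inequality for the binomial distribution \cite{Hoe63}, each of these events has probability at most \(e^{-2\delta^2n}\).

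By \eqref{eq:represents} and the hypothesis,
\[
 \langle\Theta,g_n\rangle=\int_{\Delta_n}\bigl(1-P_N(X(t_j))\bigr)u_\Theta(t)\,\dd t+\int_{\Delta_n}P_N(Y(t_j))\,\tilde u_\Theta(t)\,\dd t .
\]
Multiply by \(n!\), apply \eqref{eq:polybounds}, and take the supremum over \(\|\Theta\|\leq1\). This gives
\[
 a_n\leq2\cdot2^{-N}+4K^Ne^{-2\delta^2n}\qquad\text{for all }n\geq1,\ N\geq0 .
\]
With \(\varepsilon:=\delta^2/\log K\) and \(N:=\lfloor\varepsilon n\rfloor\), we get \(a_n\leq4\cdot2^{-\varepsilon n}+4e^{-\delta^2n}\). This contradicts \(\ell(g)=1\). Hence \(X=Y\) on \((0,1)\), and by continuity on \([0,1]\).
\end{proof}

\subsection{Construction of the path}\label{sec:path}

Fix a virtual path \(u\) representing \(g\).

\begin{claim}\label{claim:real}
For each \(f\in V^*\), the function \(X_f:=X^u_f\) does not depend on the choice of \(u\), and it takes values in \(\K\).
\end{claim}
\begin{proof}
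The first assertion follows from \eqref{eq:moments} and Lemma~\ref{lem:separation}. If \(\K=\R\), then \(\Phi\mapsto\overline{u_\Phi}\) is also a virtual path representing \(g\). Hence \(\overline{X_f}=X_f\).
\end{proof}

\begin{claim}\label{claim:inV}
There is a \(1\)-Lipschitz path \(\gamma\colon[0,1]\to V\) with \(\gamma(0)=0\) such that \(X_f(t)=\langle f,\gamma(t)\rangle\) for all \(f\in V^*\) and \(t\in[0,1]\).
\end{claim}
\begin{proof}
Let \((f_\alpha)\) be a net in the closed unit ball of \(V^*\) that converges weak* to \(f\). For \(\Theta\in E_n\) we have
\begin{equation}\label{eq:weakstar}
 \langle f_\alpha^{\otimes N}\otimes\Theta,x\rangle\longrightarrow\langle f^{\otimes N}\otimes\Theta,x\rangle\qquad\text{for all }x\in V^{\otimes(N+n)}.
\end{equation}
Indeed, this is clear for elementary tensors, whose span is dense, and the functionals have norm at most \(\|\Theta\|\).

The functions \(X_{f_\alpha}\) are \(1\)-Lipschitz and vanish at \(0\), so they lie in a compact subset of \(C([0,1];\K)\). Let \(Y\) be the uniform limit of a subnet. Passing to the limit in \eqref{eq:moments} by means of \eqref{eq:weakstar} shows that \(Y\) has the same moments as \(X_f\). By Lemma~\ref{lem:separation} with \(\tilde u=u\), we get \(Y=X_f\). Hence \(X_{f_\alpha}\to X_f\) uniformly.

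For each \(t\), the linear functional \(f\mapsto X_f(t)\in\K\) is thus weak* continuous on the unit ball of \(V^*\). By the Krein--\v Smulian theorem \cite[V.12]{Con90}, such a functional is evaluation at a point of \(V\), which we call \(\gamma(t)\). Finally, \(X_f(0)=0\) and \(|X_f(t)-X_f(s)|\leq\|f\||t-s|\) give \(\gamma(0)=0\) and the Lipschitz bound.
\end{proof}

It remains to treat functionals of higher degree. In finite dimensions every \(\Phi\in E_k\) is a sum of products of elements of \(V^*\), and the next claim follows at once from \ref{V1}. In general these products need not even separate the points of \(V^{\otimes k}\), so we use Lemma~\ref{lem:separation} once more.

\begin{claim}\label{claim:higher}
For all \(k\geq1\), \(\Phi\in E_k\) and boxes \(R\subseteq[0,1]^k\), we have \(\int_Ru_\Phi=\langle\Phi,\gamma(R)\rangle\).
\end{claim}
\begin{proof}
The case \(k=1\) is Claim~\ref{claim:inV}. Assume the claim for \(k\). Fix \(\Phi\in E_{k+1}\) and a box \(R\subseteq[0,1]^k\), and put
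\[
 Y(t):=\int_{R\times[0,t]}u_\Phi,\qquad f:=\Phi(\gamma(R)\otimes\cdot)\in V^*.
\]
It suffices to show that \(Y=X_f\).

Fix \(N,n,j\) and \(\Theta\in E_n\), and let \(\Omega=\Omega_{N,n,j}\). Let \(\Xi\in E_{kN+N+n}\) be the permutation of \(\Phi^{\otimes N}\otimes\Theta\) determined by
\[
 \Xi(c_1\otimes\dots\otimes c_N\otimes v_1\otimes\dots\otimes v_N\otimes b)=\Theta(b)\prod_{i=1}^N\Phi(c_i\otimes v_i)
\]
for \(c_i\in V^{\otimes k}\), \(v_i\in V\) and \(b\in V^{\otimes n}\). By \ref{V1} and \ref{V2},
\[
 u_\Xi(s^1,\dots,s^N,r,t)=u_\Theta(t)\prod_{i=1}^Nu_\Phi(s^i,r_i).
\]
Integrating over \(R^N\times\Omega\) and using \eqref{eq:Omega} gives
\begin{equation}\label{eq:Ymoments}
 \int_{\Delta_n}Y(t_j)^N\,u_\Theta(t)\,\dd t=\int_{R^N}u_{\Xi(\cdot\otimes g[\Omega])}.
\end{equation}

For \(x=v_1\otimes\dots\otimes v_N\otimes b\), we have \(\Xi(\cdot\otimes x)=\Theta(b)\,\Phi(\cdot\otimes v_1)\otimes\dots\otimes\Phi(\cdot\otimes v_N)\). By \ref{V1} and the induction hypothesis,
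\[
 \int_{R^N}u_{\Xi(\cdot\otimes x)}=\Theta(b)\prod_{i=1}^N\Phi(\gamma(R)\otimes v_i)=\langle f^{\otimes N}\otimes\Theta,x\rangle .
\]
The two outer expressions are linear and continuous in \(x\). They therefore agree on all of \(V^{\otimes(N+n)}\), and in particular at \(x=g[\Omega]\). By \eqref{eq:Ymoments} and \eqref{eq:moments}, the functions \(Y\) and \(X_f\) have the same moments. Lemma~\ref{lem:separation} gives \(Y=X_f\).
\end{proof}

Claim~\ref{claim:higher} says that \(u=u^\gamma\), and by Claim~\ref{claim:real} the path \(\gamma\) does not depend on \(u\). This proves Proposition~\ref{prop:technical}(ii).

\section{An explicit formula for the path}

The character in Section~\ref{sec:character} came from a maximal ideal. In a Hilbert space, a Rayleigh quotient can take its place. In this section \(V\) is a real Hilbert space, the tensor powers carry the Hilbert--Schmidt norms, and \(V^*\) is identified with \(V\).

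Let \(g\) be group-like with \(0<L:=\ell(g)<\infty\). For \(n\geq0\) and \(1\leq i\leq n+1\), define \(b_{n,i}\in V\) by
\[
 \langle b_{n,i},f\rangle:=\bigl\langle g_{n+1}^{(i)},\,f\otimes g_n\bigr\rangle,\qquad f\in V.
\]
For \(V=\R^d\), the coordinate of \(b_{n,i}\) belonging to the letter \(c\) is
\[
 \sum_{|w|=n}g_w\;g_{w_1\cdots w_{i-1}\,c\,w_i\cdots w_n}.
\]
The vectors \(b_{n,i}/\|g_n\|^2\) are the increments produced by the insertion method \cite[Proposition~6]{FCLB23}. We average their partial sums over \(n\), with weights proportional to \(\lambda^{2n}\|g_n\|^2\). For \(\lambda>0\) and \(t\geq0\), put
\begin{equation}\label{eq:formula}
 Z(\lambda):=\sum_{n\geq0}\lambda^{2n}\|g_n\|^2,\qquad
 \hat\gamma_\lambda(t):=\frac1{Z(\lambda)}\sum_{n\geq0}\lambda^{2n}\sum_{1\leq i\leq\min(\lambda t,\,n+1)}b_{n,i}.
\end{equation}
The series converge because \(\|b_{n,i}\|\leq\|g_n\|\|g_{n+1}\|\) and \(\|g_n\|\leq L^n/n!\). Since \(1\leq Z(\lambda)\leq e^{2\lambda L}\), the \emph{defect}
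\[
 \kappa(\lambda):=\lambda L-\tfrac12\log Z(\lambda)
\]
lies in \([0,\lambda L]\).

\begin{theorem}[Inversion formula]\label{thm:inversion}
Let \(\gamma\colon[0,L]\to V\) be the tree-reduced path with signature \(g\), starting at \(0\) and parametrised by arc length. Then, for all \(\lambda\geq1/L\),
\[
 \sup_{0\leq t\leq L}\|\hat\gamma_\lambda(t)-\gamma(t)\|\leq13\sqrt{\frac{L\,(1+\kappa(\lambda))}{\lambda}}.
\]
The right-hand side tends to zero as \(\lambda\to\infty\).
\end{theorem}

The error is a Rayleigh quotient of an operator \(B\). A direct estimate of \(\|Bg\|/\|g\|\) loses the factor \(e^{\kappa}\). We therefore estimate a power \(B^Ng\) with \(N\) close to \(\kappa\), for which this loss is harmless. We then return to the first power by an approximate form of the log-convexity of \(j\mapsto\|B^jg\|\) known for hyponormal operators \cite{Sta62}.

\begin{proof}
By Theorem~\ref{thm:range}, \(\Lambda_n(g)\to L\). Keeping only the term \(n=\lceil\lambda L\rceil\) of \(Z(\lambda)\) and using Stirling's formula, we find
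\[
 \tfrac12\log Z(\lambda)\geq n\log(\lambda\Lambda_n(g))-\log n!=\lambda L+o(\lambda).
\]
So \(\kappa(\lambda)=o(\lambda)\), which is the last assertion.

Replacing \(\gamma\) by \(s\mapsto\lambda\gamma(s/\lambda)\) multiplies \(g_n\) by \(\lambda^n\) and \(b_{n,i}\) by \(\lambda^{2n+1}\). It therefore suffices to prove the estimate when \(\lambda=1\) and \(L\geq1\). Write \(\kappa:=\kappa(1)\) and \(N:=1+\lfloor\kappa\rfloor\), so that \(\kappa<N\leq2L\). Fix \(t\in[0,L]\) and a unit vector \(f\in V\), and put \(k:=\lfloor t\rfloor\).

\medskip\noindent\textit{The operator.} We work in the Hilbert sum \(\bigoplus_nV^{\otimes n}\), where \(\|g\|=e^{L-\kappa}\geq1\). On the subspace of those \(\psi\) with \(\sum_nC^n\|\psi_n\|<\infty\) for all \(C>0\), define
\[
 (A\psi)_n:=\sum_{k<i\leq n+1}(f\otimes\id)\bigl(\psi_{n+1}^{(i)}\bigr),\qquad B:=A-\langle f,\gamma(L)-\gamma(t)\rangle\,\id .
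\]
The adjoint \(A^*\) acts on \(V^{\otimes n}\) by inserting \(f\) as the \(i\)th factor and summing over \(k<i\leq n+1\). Both \(A\) and \(A^*\) preserve the subspace. By \eqref{eq:grouplike}, \(\sum_{i=1}^{n+1}b_{n,i}=\|g_n\|^2\gamma(L)\). Hence \(\langle Ag,g\rangle=\|g\|^2\langle f,\gamma(L)-\hat\gamma_1(t)\rangle\). With \(\beta_j:=\|B^jg\|\), it follows that
\begin{equation}\label{eq:rayleigh}
 |\langle f,\gamma(t)-\hat\gamma_1(t)\rangle|=\frac{|\langle Bg,g\rangle|}{\|g\|^2}\leq\frac{\beta_1}{\beta_0}.
\end{equation}

\medskip\noindent\textit{A high power.} With the conventions \(s_0:=0\), and \(s_k:=L\) if \(k>n\), we have
\begin{equation}\label{eq:powers}
 (B^jg)_n=\int_{\Delta_n(L)}\langle f,\gamma(t)-\gamma(s_k)\rangle^j\,\dd\gamma(s_1)\otimes\dots\otimes\dd\gamma(s_n).
\end{equation}
This follows by induction on \(j\). Indeed, \(A\) integrates out one variable over the interval \((s_k,L)\), and so multiplies the integrand by \(\langle f,\gamma(L)-\gamma(s_k)\rangle\).

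Let \(\Gamma\) be the \(k\)th arrival time of a Poisson process of rate one, with \(\Gamma=0\) if \(k=0\). Put \(W:=|t-\min(\Gamma,L)|\), so that \(W\leq1+|\Gamma-k|\). The arrival times in \([0,L]\) have density \(e^{-L}\) on each \(\Delta_n(L)\). Thus \eqref{eq:powers} gives
\[
 \beta_N\leq\sum_{n\geq0}\int_{\Delta_n(L)}|t-s_k|^N\,\dd s=e^L\,\mathbb E[W^N]\leq e^N\beta_0\,\mathbb E[W^N].
\]
For \(0<\theta\leq\frac12\) we have \(\mathbb E[e^{\pm\theta(\Gamma-k)}]=(e^{\mp\theta}/(1\mp\theta))^k\leq e^{L\theta^2}\), and \(W^N\leq(N/(e\theta))^Ne^{\theta W}\). The choice \(\theta:=\frac13\sqrt{N/L}\) is admissible because \(N\leq2L\). It yields
\begin{equation}\label{eq:highpower}
 \beta_N\leq\bigl(3\sqrt{NL}\bigr)^N\,2e^{1/2+N/9}\,\beta_0\leq(144NL)^{N/2}\beta_0 .
\end{equation}

\medskip\noindent\textit{The commutator.} The operator \(BB^*-B^*B=AA^*-A^*A\) vanishes on \(V^{\otimes n}\) for \(n<k\). For \(n\geq k\) it acts on \(V^{\otimes n}\) as
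\[
 (n-k+1)\,\id+\sum_{k<i\leq n}\Pi_i ,
\]
where \(\Pi_i\) is the orthogonal projection onto \(\R f\) in the \(i\)th factor. To see this, expand \(AA^*\). The terms that delete the inserted factor give \((n-k+1)\,\id\). The terms that delete the original \(i\)th factor match those of \(A^*A\), with one exception: inserting immediately before or immediately after that factor gives \(\Pi_i\) twice, whereas \(\Pi_i\) occurs once in \(A^*A\). Consequently,
\begin{equation}\label{eq:commutator}
 \|B^*\psi\|^2\leq\|B\psi\|^2+\sum_{n\geq0}(2n+1)\|\psi_n\|^2 .
\end{equation}

Suppose that \(1\leq j\leq N\) and \(\beta_j\geq(NL)^{j/2}\). The numbers \(p_n:=\|(B^jg)_n\|^2/\beta_j^2\) sum to one, and \(\|(B^jg)_n\|\leq L^{j+n}/n!\) by \eqref{eq:powers}. Jensen's inequality gives
\[
 \sum_n2n\,p_n\leq\log\sum_ne^{2n}p_n\leq\log\frac{L^{2j}e^{2eL}}{(NL)^j}=2eL+j\log\frac LN\leq(2e+1)L .
\]
Hence \(\sum_n(2n+1)p_n\leq8L\). By \eqref{eq:commutator},
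\[
 \beta_j^2=\langle B^{j-1}g,B^*B^jg\rangle\leq\beta_{j-1}\bigl(\beta_{j+1}^2+8L\beta_j^2\bigr)^{1/2}.
\]
We have shown that, for \(1\leq j\leq N\),
\begin{equation}\label{eq:logconvex}
 \beta_j\geq(NL)^{j/2}\quad\Longrightarrow\quad\Bigl(\frac{\beta_{j+1}}{\beta_j}\Bigr)^2\geq\Bigl(\frac{\beta_j}{\beta_{j-1}}\Bigr)^2-8L .
\end{equation}

\medskip\noindent\textit{Conclusion.} Suppose that \((\beta_1/\beta_0)^2>152NL\). We claim that
\[
 (\beta_{j+1}/\beta_j)^2>(152N-8j)L\geq144NL\qquad\text{for }0\leq j<N .
\]
This holds for \(j=0\). If it holds for all indices below \(j\), then \(\beta_j\geq(NL)^{j/2}\) because \(\beta_0\geq1\), and \eqref{eq:logconvex} gives it for \(j\). Multiplying these \(N\) inequalities contradicts \eqref{eq:highpower}. Therefore
\[
 \beta_1/\beta_0\leq\sqrt{152NL}\leq13\sqrt{L(1+\kappa)}.
\]
As \(t\) and \(f\) were arbitrary, \eqref{eq:rayleigh} completes the proof.
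\end{proof}

\begin{remark}
The approximation \eqref{eq:formula} does not require \(L\) to be known, and the error bound depends only on the norms \(\|g_n\|\). We make no claim of a rate that is uniform over all paths of a given length.
\end{remark}

\end{document}
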